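\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{qst}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\title[The quasi-isometry problem for Coxeter groups]{The quasi-isometry problem for Coxeter groups is undecidable}
\author{Claude}
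\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no algorithm can decide whether two Coxeter groups of finite rank are quasi-isometric, even if both are right-angled and one is a standard parabolic subgroup of the other.

To this end we introduce constellations, which are patterns for gluing Euclidean reflection groups to copies of an arithmetic reflection group of $\Hyp^3$. Quasi-isometries between the resulting groups are governed by bounded solutions of a combinatorial system, and these systems encode the infinite Post correspondence problem.
\end{abstract}

\maketitle

\section{Introduction}

A Coxeter group is given by a finite labeled graph, and a great deal of its structure can be read off from that graph. One therefore expects the comparison of two such groups to be a finite task. Santos Rego and Schwer \cite{SRS} phrased this expectation in terms of the \emph{Coxeter galaxy}, a complex whose vertices are the Coxeter systems of finite rank and whose components are the isomorphism classes of their groups. Fioravanti \cite{Fio} has recently proved M\"uhlherr's twist conjecture, and with it that one can decide whether two vertices lie in the same component.

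Here we compare Coxeter groups by their large-scale geometry. The \emph{quasi-isometry problem} asks for an algorithm that decides, from two Coxeter graphs, whether the associated groups are quasi-isometric. Most work on this classification concerns right-angled Coxeter groups, for which many computable invariants and several partial solutions are known; see Dani's survey \cite{Dani} and Section~\ref{sec:history}. We prove that there is no general solution.

\subsection{Undecidability}
Write $W_\Gamma$ for the right-angled Coxeter group with defining graph~$\Gamma$.

\begin{thm}[The quasi-isometry problem is undecidable]\label{thm:main}
There is no algorithm that takes a finite simplicial graph $\Gamma$ and an induced subgraph $\Gamma'$, and decides whether $W_\Gamma$ and $W_{\Gamma'}$ are quasi-isometric. In fact, the pairs for which they are not quasi-isometric cannot be recursively enumerated. Both statements remain true if $\Gamma'$ is required to contain all but $32$ vertices of $\Gamma$.
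\end{thm}

Thus no recursively enumerable collection of computable invariants classifies right-angled Coxeter groups up to quasi-isometry. By contrast, two such groups are isomorphic only if their graphs are \cite{Rad}. The theorem also has a quantitative consequence.

\begin{cor}[No computable bound on the constants]\label{cor:constants}
There is no computable function $f$ such that any two quasi-isometric right-angled Coxeter groups of rank at most $n$ are related by an $f(n)$-quasi-isometry.
\end{cor}

\subsection{Constellations}
Our groups are amalgams over a star. The center is a product of infinite dihedral groups. Each leaf is the product of some of these factors with the reflection group of the regular ideal octahedron. The gluing data is called a \emph{constellation} (Definition~\ref{def:constellation}). A constellation $\mc K$ yields two right-angled Coxeter groups $W(\mc K)\geq W'(\mc K)$, which differ only in how often the leaves are repeated.

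A quasi-isometry between them distorts volume in each factor of each top-dimensional flat. The logarithms of these distortions form a \emph{mirror set}: a bounded set of vectors that satisfy certain linear equations, and some of whose coordinate projections have a mirror symmetry (Definition~\ref{def:mirror}).

\begin{thm}[Quasi-isometries and mirror sets]\label{thm:mirror}
Let $\mc K$ be a constellation.
\begin{enumerate}[(i)]
\item If $W(\mc K)$ and $W'(\mc K)$ are quasi-isometric, then $\mc K$ has a mirror set. (See Proposition~\ref{prop:necessary}.)
\item If $\mc K$ has a full mirror set, then $W(\mc K)$ and $W'(\mc K)$ are quasi-isometric. (See Proposition~\ref{prop:sufficient}.)
\end{enumerate}
\end{thm}

The support function of a mirror set is convex. This lets us express systems of inequalities for an unknown convex function, and such systems can detect whether the attractor of an iterated function system touches a hyperplane.

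\subsection{Comments on the methods}
We use three substantial results from the literature, due to Huang, Schwartz and Ruohonen. They are stated in Section~\ref{sec:prelim}.

Several other ideas have precedents. Recovering a tree of spaces from its flats goes back to Kapovich--Leeb \cite{KL}, and our leaves resemble the pieces of the graph manifolds of Frigerio--Lafont--Sisto \cite{FLS}. The need to keep stretch factors bounded along a tree appears in Cashen's work on tubular groups \cite{Cas}. Behrstock--Neumann \cite{BN} identified arithmetic pieces as the difficult case in the classification of $3$-manifold groups. Counting points under a bijection to constrain a quasi-isometry is a method used by Dymarz \cite{Dym}. Post's problem was encoded in attractors by Dube \cite{Dube}, and Monniaux \cite{Mon} used points on a parabola to make convex invariants follow a computation.

What drives our construction is an arithmetic fact (Lemma~\ref{lem:multipliers}): a commensuration of the octahedral group that expands one cusp must contract another by exactly the same factor.

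\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes terminology. Constellations and their groups are defined in Section~\ref{sec:constellations}, and Theorem~\ref{thm:mirror} is proved in Section~\ref{sec:geometry}. Section~\ref{sec:computing} contains the reduction from Post's problem and the proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:constants}. We close with known results and open questions in Section~\ref{sec:history}.

\section{Preliminaries}\label{sec:prelim}

We refer to \cite{Davis} for background on Coxeter groups, all of which have finite rank here.

\begin{dfn}[Right-angled Coxeter groups]
For a finite simplicial graph $\Gamma$, the group $W_\Gamma$ is generated by the vertices of $\Gamma$, subject to the relations that each vertex is an involution and that adjacent vertices commute. A \emph{standard parabolic subgroup} is one generated by a set of vertices.
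\end{dfn}

We give $W_\Gamma$ its word metric, in which standard parabolic subgroups are convex. Paths in $W_\Gamma$ are edge paths in the Cayley graph, and $\mc N_R(X)$ is the closed $R$-neighborhood of $X$. The Cayley graph is the $1$-skeleton of the \emph{Davis complex}, a $\mathrm{CAT}(0)$ cube complex whose cubes correspond to the cosets of the subgroups generated by cliques.

\begin{dfn}[Quasi-isometries]
A map $\phi\colon X\to X'$ of metric spaces is a \emph{$C$-quasi-isometry} if there is a map $\psi\colon X'\to X$ such that $\phi$ and $\psi$ send points at distance $r$ to points at distance at most $Cr+C$, and $\psi\phi$ and $\phi\psi$ move each point by at most $C$.
\end{dfn}

The first result holds for universal covers of compact weakly special cube complexes. These include the Davis complexes above, and we state only that case.

\begin{thm}[Top-dimensional flats {\cite[Theorem~1.3]{HuangFlats}}]\label{thm:huang}
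Let $\phi$ be a quasi-isometry between two $n$-dimensional Davis complexes of right-angled Coxeter groups. There is a constant $C$ such that the image of every $n$-flat is at Hausdorff distance at most $C$ from an $n$-flat.
\end{thm}

An isometry $g$ of $\Hyp^3$ \emph{commensurates} a lattice $P$ if $P\cap g^{-1}Pg$ has finite index in both $P$ and $g^{-1}Pg$.

\begin{thm}[Rigidity of nonuniform lattices \cite{Sch}]\label{thm:schwartz}
Let $P$ be a nonuniform lattice in $\mathrm{Isom}(\Hyp^3)$ and let $o\in\Hyp^3$. For every quasi-isometry $\phi\colon P\to P$ there is an isometry $g$ commensurating $P$ such that $\sup_{p\in P}d(\phi(p)o,gpo)<\infty$.
\end{thm}

\begin{thm}[The infinite Post correspondence problem \cite{Ruo}, see also \cite{Fin}]\label{thm:post}
Given pairs $(u_1,v_1),\dots,(u_m,v_m)$ of nonempty words over $\{0,1\}$, it is undecidable whether there is an infinite sequence $r_1,r_2,\dots$ with $u_{r_1}u_{r_2}\cdots=v_{r_1}v_{r_2}\cdots$.
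\end{thm}

We call such a list of pairs a \emph{Post instance}, and such a sequence an \emph{infinite solution}.

\section{Constellations and their Coxeter groups}\label{sec:constellations}

\subsection{The octahedral group}
We use the upper half-space model of $\Hyp^3$, with boundary $\CC\cup\{\infty\}$. From now on $P$ is the group generated by the reflections in the faces of the regular ideal octahedron with vertices $0,\infty,\pm1,\pm\ii$. It is a nonuniform lattice, and it is the right-angled Coxeter group on the $1$-skeleton of a cube.

The stabilizer of $\infty$ is the standard parabolic subgroup $D\cong D_\infty\times D_\infty$ generated by the reflections in the sides of the square with vertices $\pm1,\pm\ii$. We identify $P/D$ with the orbit $\mc C=P\cdot\infty$. Let $U$ be the symmetry group of the square, consisting of the maps $z\mapsto\ii^jz$ and $z\mapsto\ii^j\bar z$.

\begin{lem}[Cusps diverge and do not separate]\label{lem:cusps}
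For every $R$ there is an integer $R'$ with the following properties.
\begin{enumerate}[(i)]
\item The $R$-neighborhoods of two distinct cosets of $D$ in $P$ meet in a set of diameter at most~$R'$.
\item Any two elements at distance at least $R'$ from a coset $pD$ are joined by a path that avoids $\mc N_R(pD)$.
\end{enumerate}
\end{lem}

\begin{proof}
Remove from $\Hyp^3$ a $P$-invariant family of open horoballs with disjoint closures, one for each parabolic point. Then $P$ acts geometrically on the remaining space $\mc H$ with its path metric, and $D$ corresponds to the horosphere at $\infty$. For each $\eps>0$, the group $D$ acts cocompactly on the part of $\mc H$ of height at least $\eps$. So a point of $\mc H$ is far from that horosphere exactly when its height is small.

Only finitely many $D$-orbits of the other horospheres reach height $\eps$, and each such horosphere has a compact part of height at least $\eps$. This gives (i). For (ii) it suffices to see that the part of $\mc H$ of height less than $\eps$ is path connected. Join two of its points by a Euclidean segment. Each passage through a horoball can be replaced by a path on its boundary, since the part of a horosphere of height less than $\eps$ is connected.
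\end{proof}

Let $g$ be an isometry with $g\mc C=\mc C$, and let $\xi\in\mc C$. Choose $p,p'\in P$ with $p\infty=\xi$ and $p'\infty=g\xi$. Then $p'^{-1}gp$ acts on $\CC$ as a similarity. Its linear part is the \emph{multiplier} of $g$ at $\xi$, and is well defined up to multiplication by $U$ on either side. Its scale factor is the \emph{ratio} of $g$ at $\xi$.

\begin{lem}[Multipliers]\label{lem:multipliers}
{\ }
\begin{enumerate}[(i)]
\item If $g$ commensurates $P$ and $g\mc C=\mc C$, then the set of ratios of $g$ at the points of $\mc C$ is closed under inversion.
\item Let $m\in\Z$ and $u\in U$. The isometry $g$ extending $3^mu$ commensurates $P$ and satisfies $g\mc C=\mc C$. Each of its multipliers lies in $3^{m'}U$ for some integer $m'$ with $|m'|\leq|m|$ and $m'\equiv m \pmod 2$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Lambda$ be the lattice generated by $\mathrm{PGL}_2(\Z[\ii])$ and complex conjugation. Its set of parabolic points is $\Q(\ii)\cup\{\infty\}$. Reduction modulo $1+\ii$ maps this set onto $\mathbb P^1(\mathbb F_2)$ and divides it into three \emph{classes}, which $\Lambda$ permutes. In terms of the $(1+\ii)$-adic valuation $v$, with $v(\infty)=-\infty$, the classes are $\{v>0\}$, $\{v=0\}$ and $\{v<0\}$.

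One generator of $P$ is $z\mapsto1+\ii-\ii\bar z$, which lies in $\Lambda$ and preserves each class. The others are its conjugates under the subgroup of $\Lambda$ generated by $z\mapsto\ii z$ and $z\mapsto1/z$. Hence $P$ preserves each class and has finite index in $\Lambda$. Every parabolic point is in the $P$-orbit of a vertex of the octahedron, and $\infty$ is the only vertex with $v<0$. Therefore $\mc C=\{v<0\}$.

The elements of $\Lambda$ fixing $\infty$ have linear part in $U$. We may thus compute multipliers using $p,p'\in\Lambda$, and do so at any parabolic point. Consider $g_\delta(z)=\delta z$ with $0\neq\delta\in\Z[\ii]$, and a point $a/b$ in lowest terms. The matrix $\mathrm{diag}(\delta,1)$ sends $(a,b)$ to $e=\gcd(\delta,b)$ times a primitive vector. Choose $p,p'\in\mathrm{SL}_2(\Z[\ii])$ with these two primitive vectors as first columns. Then $p'^{-1}g_\delta p$ is upper triangular with diagonal $(e,\delta/e)$, so the multiplier is
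\begin{equation}\label{eq:multiplier}
z\longmapsto (e^2/\delta)\,z .
\end{equation}

In (i), the isometry $g$ permutes the parabolic points, so up to complex conjugation it lies in $\mathrm{PGL}_2(\Q(\ii))$. By the Smith normal form, $g=\lambda_1g_\delta\lambda_2$ with $\lambda_1,\lambda_2\in\Lambda$. Now $g_\delta$ maps the class $\lambda_2\mc C$ onto a class and shifts $v$ by $v(\delta)$, which forces $v(\delta)=0$. For each divisor $e$ of $\delta$, the class $\lambda_2\mc C$ then contains one of the points $(1+\ii)^j/e$ with $j\in\{-1,0,1\}$. So the ratios of $g$ on $\mc C$ are exactly the numbers $|e^2/\delta|$ with $e\mid\delta$. Replacing $e$ by $\delta/e$ inverts this number.

In (ii), the map $g$ preserves $v$ and commensurates $\Lambda$, and it lies in $\Lambda g_\delta\Lambda$ for $\delta=3^{|m|}$. As $3$ is prime in $\Z[\ii]$, the claim follows from \eqref{eq:multiplier}.
\end{proof}

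\subsection{Definition of the groups}

\begin{dfn}[Constellation]\label{def:constellation}
A \emph{constellation} $\mc K$ consists of a finite set $N$ of \emph{blocks}, a \emph{dimension} $d_l\geq1$ for each $l\in N$, and a nonempty finite set of \emph{types}. A type is a triple $\tau=(q,J,c)$ with $q\in N$, $d_q=2$, $J\subseteq N\setminus\{q\}$ and $c\in\{0,1\}$. We write
\[
J_\tau=J,\qquad Y_\tau=J\cup\{q\},\qquad I_\tau=N\setminus Y_\tau,
\]
and require the following.
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} $I_\tau\neq\varnothing$ and $Y_\tau\not\subseteq J_{\tau'}$ for all types $\tau,\tau'$.
\item\label{K2} The numbers $\sum_{l\in Y_\tau}d_l$ are distinct for distinct types.
\item\label{K3} For all blocks $l\neq l'$, one of the sets $Y_\tau$ or $J_\tau$ contains $l$ but not $l'$.
\end{enumerate}
\end{dfn}

If $d_l=2$, put $E_l=\CC$ and $A_l=D$. Otherwise put $E_l=\R^{d_l}$, and let $A_l\cong D_\infty^{d_l}$ be generated by the reflections in the faces of $[-\frac12,\frac12]^{d_l}$. For $X\subseteq N$ write $E_X$ and $A_X$ for the products over $X$, and put $A=A_N$. We identify $A_X$, as a set, with the lattice $A_X\cdot0\subseteq E_X$.

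For a type $\tau=(q,J,c)$ let $B_\tau=P\times A_J$. It contains $A_{Y_\tau}$ as the subgroup $D\times A_J$.

\begin{dfn}[Groups of a constellation]
The group $W(\mc K)$ is obtained from $A$ by amalgamating, for each type $\tau=(q,J,c)$, exactly $9^c$ copies of $B_\tau$ along $A_{Y_\tau}$. The group $W'(\mc K)$ is defined in the same way with one copy of each $B_\tau$.
\end{dfn}

All amalgamations are along standard parabolic subgroups. So both groups are right-angled Coxeter groups, and their graphs are computable from $\mc K$. Each copy of $B_\tau$ adds four vertices to the graph of $A$, and $W'(\mc K)$ is a standard parabolic subgroup of $W(\mc K)$.

\begin{dfn}[Mirror sets]\label{def:mirror}
A \emph{mirror set} for $\mc K$ is a nonempty bounded set $S\subseteq\R^N$ such that, for every type $\tau=(q,J,c)$ and every $s\in S$,
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} $\sum_{l\in I_\tau}s_l=c$, and
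\item\label{M2} there is $s'\in S$ that agrees with $s$ on $J$ and has $s'_q=-s_q$.
\end{enumerate}
It is \emph{full} if $S\subseteq\Z^N$ and if in \ref{M2} one can prescribe $s'_q$ to be any integer $m$ with $|m|\leq|s_q|$ and $m\equiv s_q\pmod 2$.
\end{dfn}

\section{The large-scale geometry of a constellation}\label{sec:geometry}

In this section we prove Theorem~\ref{thm:mirror}. Fix $\mc K$ and write $W=W(\mc K)$ and $W'=W'(\mc K)$.

\subsection{The tree of flats and pieces}
In either group, call the left cosets of $A$ \emph{flats}, and those of the copies of $B_\tau$ \emph{pieces of type $\tau$}. These are the vertices of the Bass--Serre trees $T$ of $W$ and $T'$ of $W'$. A flat and a piece of type $\tau=(q,J,c)$ are adjacent when they intersect. The intersection is a coset of $A_{Y_\tau}$, which we call the \emph{seam} of the edge and denote by the same letter as the edge.

A choice of base point identifies a flat with $A$ and a piece with $P\times A_J$. The edges at a piece are indexed by $P/D=\mc C$, and their seams $pD\times A_J$ partition the piece. The sets $\{p\}\times A_J$ are its \emph{fibers}. The edges of type $\tau$ at a flat are indexed by $A_{I_\tau}\times\{1,\dots,9^c\}$ in $T$, and by $A_{I_\tau}$ in $T'$.

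We will often use the usual separation property of amalgams: if an edge lies between two vertices of the tree, then every path joining the corresponding cosets meets its seam. In particular, distinct flats are at infinite Hausdorff distance. Call two distinct flats \emph{neighbors} if they are adjacent to a common piece.

\begin{lem}[Recognizing neighbors]\label{lem:neighbors}
Distinct flats $F_1,F_2$ are neighbors if and only if, for every third flat $F$ and every $R$, some path from $F_1$ to $F_2$ avoids $\mc N_R(F)$.
\end{lem}

\begin{proof}
If they are not neighbors, then some flat lies between them in the tree and meets every such path.

Suppose both are adjacent to a piece $B$ of type $\tau$, and let $e$ be the edge at $B$ pointing towards $F$. Then $d(x,F)\geq d(x,e)$ for $x\in B$. Call $x\in B$ \emph{deep} if $d(x,e)\geq R'$, with $R'$ as in Lemma~\ref{lem:cusps}. By that lemma, any two deep points are joined by a path avoiding $\mc N_R(F)$, and every seam of $B$ other than $e$ contains deep points. We are done unless $e$ leads to $F_1$ or $F_2$, say to $F_1$.

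In that case the geodesic from $B$ to $F$ passes through $F_1$ and then through a piece of some type $\tau'$, along two distinct edges $e_1,e_2$ of that piece. Suppose $e\subseteq\mc N_r(F)$ for some $r$. Then $e\subseteq\mc N_r(e_1)\cap\mc N_r(e_2)$. By Lemma~\ref{lem:cusps}(i), the seam $e$ lies in a bounded neighborhood of a coset of $A_{J_{\tau'}}$ in $F_1$. This gives $Y_\tau\subseteq J_{\tau'}$, contrary to \ref{K1}.

So some $x\in e$ has $d(x,F)>R+R'$. The stabilizer of the edge acts transitively on its seam, so a path of length $R'$ joins $x$ to a deep point. This path avoids $\mc N_R(F)$, and we continue to $F_2$ as before.
\end{proof}

\begin{prop}[Quasi-isometries respect the tree]\label{prop:tree}
Let $\phi\colon W\to W'$ be a quasi-isometry. There are a type-preserving isomorphism $T\to T'$, denoted by a prime, and a constant $C$ such that $\phi(X)$ is at Hausdorff distance at most $C$ from $X'$ for every flat, piece or seam $X$. Moreover, $\phi$ maps each fiber of a piece $B$ into the $C$-neighborhood of a fiber of $B'$.
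\end{prop}

\begin{proof}
The graph of $P$ has no triangles, so the cliques in the graph of $B_\tau$ have at most $\dim E_{Y_\tau}<\dim E_N$ vertices. Thus both Davis complexes have dimension $\dim E_N$, and their top-dimensional cubes lie in the pairwise disjoint subcomplexes spanned by the cosets of $A$. These subcomplexes are therefore exactly the top-dimensional flats. Theorem~\ref{thm:huang}, applied to $\phi$ and a quasi-inverse, gives a bijection $F\mapsto F'$ with a uniform bound on the Hausdorff distance from $\phi(F)$ to $F'$.

By Lemma~\ref{lem:neighbors}, this bijection and its inverse preserve neighbors. The pieces correspond to the maximal sets of pairwise neighboring flats, so the bijection extends to an isomorphism $T\to T'$.

Let $x$ lie in a seam $F\cap B$. Then $x$ is at distance one from another flat $F_1$ adjacent to $B$. So $\phi(x)$ is uniformly close to both $F'$ and $F_1'$, and hence to the seam $F'\cap B'$ that separates them. The same holds for a quasi-inverse. This proves the assertion for seams, and for pieces as they are unions of seams. Corresponding seams are quasi-isometric, so they have the same dimension, and \ref{K2} shows that types are preserved.

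Finally, a fiber of $B$ lies in the $1$-neighborhoods of two distinct seams of $B$. Its image is thus uniformly close to two distinct seams of $B'$, and Lemma~\ref{lem:cusps}(i) applies.
\end{proof}

\subsection{From quasi-isometries to mirror sets}

\begin{prop}[Volume distortions]\label{prop:necessary}
If $W$ and $W'$ are quasi-isometric, then $\mc K$ has a mirror set.
\end{prop}

\begin{proof}
Let $\phi$ be a quasi-isometry. After choosing base points in $F$ and $F'$, it induces for each flat $F$ a quasi-isometry $\phi_F$ of $E_N$, with constants independent of $F$.

By Proposition~\ref{prop:tree}, each set $X=Y_\tau$ or $X=J_\tau$ has the following property: if $x-y\in E_X$, then $\phi_F(x)-\phi_F(y)$ is uniformly close to $E_X$. This property passes to intersections, so by \ref{K3} it holds for singletons. Changing one block at a time, we see that the $l$-th component of $\phi_F(x)$ depends only on $x_l$, up to a uniform error. The same is true of a quasi-inverse. Hence $\phi_F$ is uniformly close to a product of quasi-isometries $\phi_{F,l}\colon E_l\to E_l$ with uniform constants.

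There are countably many flats. By the Arzel\`a--Ascoli argument there is one sequence of integers $n\to\infty$ along which all the maps $x\mapsto\phi_{F,l}(nx)/n$ converge locally uniformly. The limits $h_{F,l}$ are uniformly bi-Lipschitz homeomorphisms. Let $O_l$ be the closed unit ball of $E_l$, and define $s(F)\in\R^N$ by
\[
s_l(F)=\log_9\frac{\vol h_{F,l}(O_l)}{\vol O_l}.
\]
Changing base points composes $h_{F,l}$ with linear isometries, so it does not affect $s(F)$. The set $S$ of all $s(F)$ is bounded. We check \ref{M1} and \ref{M2} for a type $\tau=(q,J,c)$.

Let $O$ and $h$ be the products of the $O_l$ and the $h_{F,l}$ over $I=I_\tau$. On the edges of type $\tau$ at $F$, the tree isomorphism gives a bijection
\[
\theta\colon A_I\times\{1,\dots,9^c\}\longrightarrow A_I
\]
at bounded distance from $\prod_{l\in I}\phi_{F,l}$. Fix $\eps>0$. For large $n$ in our sequence, $\theta$ maps the points over $nO$ into $n\,\mc N_\eps(h(O))$, and $\theta^{-1}$ maps the lattice points of $n\,h(O)$ to points over $n\,\mc N_\eps(O)$. The boundary of $h(O)$ is a null set. Counting lattice points therefore gives $\vol h(O)=9^c\vol O$, which is \ref{M1}.

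Now let $B$ be a piece of type $\tau$. By Proposition~\ref{prop:tree}, applied to $\phi$ and a quasi-inverse, the induced map $B\to B'$ has the form
\[
(p,a)\longmapsto(\bar\phi(p),\psi(p,a))
\]
up to bounded error, where $\bar\phi$ is a quasi-isometry of $P$ that coarsely permutes the cosets of $D$. Let $g$ be the isometry given for $\bar\phi$ by Theorem~\ref{thm:schwartz}.

Consider any flat $F$ adjacent to $B$, with seam $pD\times A_J$, and let $p'D\times A_J$ be the corresponding seam of $B'$. The only limit point of $pD\cdot o$ is $p\infty$, so $gp\infty=p'\infty$. In particular $g\mc C=\mc C$. Use $(p,1)$ and $(p',1)$ as base points of $F$ and $F'$. Then $\prod_{l\in J}\phi_{F,l}$ is at finite distance from $\psi(p,\cdot)$, and hence from $\psi(1,\cdot)$. So for $l\in J$ the number $s_l(F)$ is the same for all flats $F$ adjacent to $B$.

The map $\phi_{F,q}$ is at finite distance from the similarity $p'^{-1}gp$, because points of fixed heights at bounded hyperbolic distance have projections to $\CC$ at bounded distance. So $3^{s_q(F)}$ is the ratio of $g$ at $p\infty$. Lemma~\ref{lem:multipliers}(i) now gives \ref{M2}.
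\end{proof}

\subsection{From mirror sets to quasi-isometries}

\begin{prop}[Building a quasi-isometry]\label{prop:sufficient}
If $\mc K$ has a full mirror set $S$, then $W$ and $W'$ are quasi-isometric.
\end{prop}

\begin{proof}
For $s\in S$ let $\mc L(s)$ be the set of linear maps $L=\prod_l L_l$ of $E_N$ with
\[
L_l\in3^{s_l}U\ \text{ if }d_l=2,\qquad L_l=\mathrm{diag}(\pm9^{s_l},\pm1,\dots,\pm1)\ \text{ otherwise}.
\]
Each $L_l$ is rational with respect to the lattice $A_l$, and $|\det L_l|=9^{s_l}$. The union $\mc L$ of the sets $\mc L(s)$ is finite. It is closed under composition on either side with linear parts of elements of $A$. For $L\in\mc L$ let $f_L\colon A\to A$ be obtained from $L$ by rounding to a nearest lattice point in each block.

Let $X\in T$ and $X'\in T'$ be two flats, or two pieces of the same type. A \emph{$C$-matching} consists of a $C$-quasi-isometry $f\colon X\to X'$ and a type-preserving bijection $e\mapsto e'$ from the edges at $X$ to those at $X'$, subject to one condition. For each edge $e$, of type $\tau$ say, there must be $x\in e$, $x'\in e'$ and $L\in\mc L$ with
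\begin{equation}\label{eq:match}
d\bigl(f(xa),\,x'f_L(a)\bigr)\leq C\qquad\text{for all }a\in A_{Y_\tau}.
\end{equation}

\smallskip\noindent
\emph{Claim. There is $C$ with the following property. Given such $X,X'$, edges $e$ at $X$ and $e'$ at $X'$ of the same type, and any $x\in e$, $x'\in e'$, $L\in\mc L$, some $C$-matching sends $e$ to $e'$ and satisfies \eqref{eq:match} for these $x,x',L$.}
\smallskip

After translating we may assume that $x$ and $x'$ are the identity elements. This leaves finitely many cases, so it suffices to find a constant for each. Let $L\in\mc L(s)$.

Suppose $X$ and $X'$ are flats, and take $f=f_L$. For a type $\tau=(q,J,c)$ put $I=I_\tau$. By \ref{M1} the restriction $L_I$ has determinant $\pm9^c$. Choose a finite index sublattice $M$ of the lattice $A_I$ with $L_IM\subseteq A_I$. Then $M$ has as many orbits on $A_I\times\{1,\dots,9^c\}$ as $L_IM$ has on $A_I$. So there is an equivariant bijection between these sets, and it is at bounded distance from $L_I$. We use these bijections on the edges, exchanging two values if necessary so that $e\mapsto e'$. For any other edge $e_1$, pick $x_1\in e_1$ and a point $x_1'\in e_1'$ nearest to $f(x_1)$. The affine map $x_1'^{-1}\circ L\circ x_1$ has linear part in $\mc L$ and uniformly bounded translation part. This gives \eqref{eq:match} for $e_1$.

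Suppose $X$ and $X'$ are pieces of type $(q,J,c)$. Let $g$ be the isometry of $\Hyp^3$ extending $L_q$. By Lemma~\ref{lem:multipliers}(ii), the group $P_0=P\cap g^{-1}Pg$ has finite index in $P$. Define a quasi-isometry $\bar g$ of $P$ by $\bar g(p_0t)=gp_0g^{-1}$, for $p_0\in P_0$ and $t$ in a fixed set of coset representatives. Then $d(\bar g(p)o,gpo)$ is bounded. Take $f=\bar g\times f_L|_{A_J}$, and match the edges by the action of $g$ on $\mc C$. As $g$ fixes $\infty$, we have $e\mapsto e'$, and \eqref{eq:match} holds with the given data.

Consider another edge, indexed by $p\infty$, and let $gp\infty=p'\infty$. With $x=(p,1)$ and $x'=(p',1)$ as base points, $f$ is at bounded distance on this seam from $3^mu\times L_J$, where $3^mu$ is the multiplier of $g$. By Lemma~\ref{lem:multipliers}(ii) and fullness, some $s'\in S$ agrees with $s$ on $J$ and has $s'_q=m$. So $3^mu\times L_J$ extends to an element of $\mc L(s')$, and \eqref{eq:match} holds for this edge. One constant works for all edges, because $f$ is $P_0$-equivariant and $P_0$ has finitely many orbits on $\mc C$. This proves the claim.

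\smallskip
Start with one matching of flats and apply the claim repeatedly, moving outwards in the trees. We get an isomorphism $T\to T'$ and $C$-quasi-isometries $f_X\colon X\to X'$ such that the maps at the two ends of each edge differ by at most $2C$ on its seam. The flats partition both groups. Define $\phi$ to be $f_F$ on each flat $F$, and define $\psi\colon W'\to W$ from quasi-inverses of the $f_F$. Both composites are at bounded distance from the identity.

On each piece $B$, the map $\phi$ is within $2C$ of $f_B$. On $B'$, the map $\psi$ is uniformly close to a quasi-inverse of $f_B$, since by \eqref{eq:match} each seam is mapped coarsely onto its partner. Every edge of either Cayley graph lies in a flat or a piece. So $\phi$ and $\psi$ are Lipschitz, and $\phi$ is a quasi-isometry.
\end{proof}

\section{Computing with constellations}\label{sec:computing}

We now pass from Post instances to constellations in three steps, which we present in reverse order. Linear forms on $\R^d$ are called \emph{integral} if their coefficients are integers. For a set $V$ of linear forms and $\Omega\subseteq\R^d$, a \emph{level set} of $V$ in $\Omega$ is a maximal nonempty subset on which every form in $V$ is constant. Spans are taken over $\R$.

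\subsection{Balance systems}

\begin{dfn}[Balance system]
A \emph{balance system} in $d$ variables is a finite list of \emph{constraints} $(V,\ell,c)$. Here $V$ is a finite set of integral linear forms on $\R^d$, the form $\ell\in\spn V$ is integral, and $c\in\{0,1\}$.
\begin{enumerate}[(i)]
\item A \emph{discrete solution} is a nonempty finite set $\Omega\subseteq\Z^d$ with functions $\alpha,\beta\colon\Omega\to\Z$ such that, for every constraint and every level set $Z$ of $V$ in $\Omega$,
\[
\max_Z\alpha-\max_Z\beta=\ell(Z)+c.
\]
\item A \emph{convex solution} is a pair of convex functions $\Psi_\pm\colon(\R^d)^*\to\R$ such that, for every constraint,
\[
\Psi_+(u)=\Psi_-(u+\ell)+c\qquad\text{for all }u\in\spn V.
\]
\end{enumerate}
\end{dfn}

\begin{prop}[From balance systems to constellations]\label{prop:balance}
From a balance system one can compute a constellation $\mc K$ such that a discrete solution yields a full mirror set, and a mirror set yields a convex solution. The number of types with $c=1$ equals the number of constraints with $c=1$.
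\end{prop}

\begin{proof}
Let the constraints be $(V_j,\ell_j,c_j)$ for $1\leq j\leq k$. We first construct the blocks and a list of equations of the form $\sum_{l\in I}s_l=0$.

Begin with $d$ blocks, whose coordinates we call $x=(x_1,\dots,x_d)$. An equation containing exactly one new block makes its value the negative of a sum of old values. In this way we can create any number of blocks with values $\pm x_i$, and then a new block whose value is any given integral linear form in $x$. For each $j$ create a set $J_j$ of new blocks, with values $\ell_j(x)$ and $\pm f(x)$ for $f\in V_j$. These values add up to $\ell_j(x)$.

Next add blocks $q_1,\dots,q_k$ and $z$, with no equations. Let $N_1$ be the set of blocks so far, and put $\sigma=\sum_{l\in N_1}s_l$. Give each $l\in N_1$ four new \emph{companions} $l_1,\dots,l_4$, with the six equations
\[
s_a+s_b=0\qquad\text{for }a\in\{l,l_1,l_2\},\ b\in\{l_3,l_4\}.
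\]
The values of these companions are determined by $s_l$ and add up to zero. Finally add a block $q_0$, and let $N$ be the set of all blocks. The types are
\[
\bigl(q_0,\ N\setminus(I\cup\{q_0\}),\ 0\bigr)\ \text{ for each equation }I,
\qquad
\bigl(q_j,\ J_j\cup\{q_0\},\ c_j\bigr)\ \text{ for }1\leq j\leq k.
\]
We call them \emph{equation types} and \emph{constraint types}. The blocks $q_0,\dots,q_k$ get dimension $2$. The other blocks get distinct powers of two greater than $2k+2$.

We check that this is a constellation. All sets $I_\tau$ are nonempty. Every $Y_\tau$ contains $q_0$, so it is not contained in $J_{\tau'}$ if $\tau'$ is an equation type. Every $Y_\tau$ also contains a companion or one of $q_1,\dots,q_k$, so it is not contained in $J_{\tau'}$ if $\tau'$ is a constraint type. This proves \ref{K1}. The sets $Y_\tau\setminus\{q_0,\dots,q_k\}$ are pairwise distinct, and the dimension of $E_{Y_\tau}$ determines this set. This proves \ref{K2}. For \ref{K3} let $l\neq l'$. If $l'=q_0$, use $J_\tau$ for an equation that omits $l$. Otherwise $l'$ occurs in at least two equations with two terms. One of them omits $l$, and we use its set $Y_\tau$.

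For the equation types, \ref{M1} is our list of equations. Given these, \ref{M1} for the $j$-th constraint type reads
\[
s_{q_j}=\sigma-\ell_j(x)-c_j .
\]
Because of the free block $z$, the solutions of \ref{M1} are parametrized by arbitrary triples $(x,\sigma,s_{q_0})$, and integer triples give integer solutions. Two solutions agree on $J_j$ exactly when the forms in $V_j$ take the same values on them.

Given a discrete solution, let $S$ consist of the integer triples $(x,\sigma,0)$ with
\[
x\in\Omega,\qquad -2\beta(x)-R\leq\sigma\leq2\alpha(x)+R,
\]
where the integer $R$ is so large that all these intervals contain $0$. Over a level set $Z$ of $V_j$, the values of $\sigma$ fill an interval of integers with midpoint $\max_Z\alpha-\max_Z\beta=\ell_j(Z)+c_j$. So the values of $s_{q_j}$ fill an interval symmetric about $0$. For the equation types there is nothing to check, as $s_{q_0}=0$. Thus $S$ is a full mirror set.

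Conversely, given a mirror set $S$, put $\Psi_\pm(u)=\sup_S\,(u(x)\pm\sigma/2)$. These functions are finite and convex. By \ref{M2}, each point of $S$ has a partner in $S$ with the same values of $V_j$ and with $\sigma/2+\sigma'/2=\ell_j(x)+c_j$. Taking suprema in both directions gives $\Psi_+(u)=\Psi_-(u+\ell_j)+c_j$ for $u\in\spn V_j$.
\end{proof}

\subsection{Inequalities for a convex function}

\begin{dfn}[Inequality system]
An \emph{inequality system} in $d$ variables is a finite list of quadruples $(V,a,b,c)$. Here $V$ is a finite set of integral linear forms on $\R^d$, the forms $a,b$ are integral, and $c\in\{0,1\}$. It is \emph{solvable} if some convex function $\Psi\colon(\R^d)^*\to\R$ satisfies
\begin{equation}\label{eq:ineq}
\Psi(a+u)+c\leq\Psi(b+u)\qquad\text{for all }u\in\spn V
\end{equation}
for every quadruple. It is \emph{strongly solvable} if there are a convex function $\Psi$ and positive numbers $\eps,R_1,\dots,R_d$ such that $\Psi(u)-\sum_iR_i|u_i|$ is bounded and \eqref{eq:ineq} holds with every $c$ replaced by $\eps$.
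\end{dfn}

\begin{lem}[Discretization]\label{lem:discretize}
If an inequality system is strongly solvable, then there are a nonempty finite set $\Omega\subseteq\Z^d$ and functions $\alpha,\beta\colon\Omega\to\Z$ such that, for every quadruple and every level set $Z$ of $V$,
\begin{equation}\label{eq:gaps}
\max_Z(\beta+b)\geq\max_Z(\beta+a)+1,\qquad \max_Z(\alpha-b)\geq\max_Z(\alpha-a)+1.
\end{equation}
\end{lem}

\begin{proof}
The Legendre transform $\psi(x)=\sup_u(u(x)-\Psi(u))$ is finite exactly on the box $Q=\prod_i[-R_i,R_i]$. A finite lower semicontinuous convex function on a polytope is continuous \cite[Theorem~10.2]{Roc}, so $\psi$ is uniformly continuous on $Q$.

Fix a quadruple and $x\in Q$. For $u\in\spn V$ we have
\[
\Psi(b+u)\geq\Psi(a+u)+\eps\geq u(x)+a(x)-\psi(x)+\eps .
\]
By the Hahn--Banach theorem, this affine minorant on $b+\spn V$ extends to an affine minorant of $\Psi$ on the whole space. Its slope is a point $x'\in Q$ such that $V$ vanishes on $x'-x$ and
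\begin{equation}\label{eq:slope}
b(x')-\psi(x')\geq a(x)-\psi(x)+\eps .
\end{equation}

For a large integer $n$ put $\Omega=nQ\cap\Z^d$ and $\beta(y)=\lfloor-n\psi(y/n)\rfloor$. Given $y\in\Omega$, take $x'$ as above for $x=y/n$. The common kernel of $V$ meets each closed orthant in a cone generated by finitely many integer vectors. Write $nx'-y$ as a nonnegative combination of the generators of one such cone, round the coefficients down, and add the result to $y$. We obtain an integer point $y'$ that lies coordinatewise between $y$ and $nx'$. So $y'\in\Omega$, it is in the same level set as $y$, and its distance from $nx'$ is bounded independently of $n$ and $y$. By \eqref{eq:slope} and uniform continuity,
\[
\beta(y')+b(y')\geq\beta(y)+a(y)+n\eps-o(n)
\]
uniformly in $y$. This gives the first inequality of \eqref{eq:gaps} for large $n$. As $\Omega=-\Omega$, the second follows on setting $\alpha(y)=\beta(-y)$.
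\end{proof}

\begin{prop}[From inequalities to balance systems]\label{prop:gadget}
From an inequality system one can compute a balance system with the following properties. If the former is strongly solvable, the latter has a discrete solution. If the latter has a convex solution, the former is solvable. Both have the same number of entries with $c=1$.
\end{prop}

\begin{proof}
For each quadruple $(V,a,b,c)$ introduce three new variables $r,p,w$ and four constraints:
\begin{align*}
&\text{(B1)}\quad (V\cup\{a,r\},\ r,\ 0), &&\text{(B2)}\quad (V\cup\{a,r,p\},\ r+a-p,\ 0),\\
&\text{(B3)}\quad (V\cup\{p,w\},\ p-w,\ c), &&\text{(B4)}\quad (V\cup\{b,w\},\ b-w,\ 0).
\end{align*}

Let $\Psi_\pm$ be a convex solution and $u\in\spn V$. By (B1) and (B2),
\[
\Psi_-(u+a)=\Psi_+(u+a-r)=\Psi_-(u+2a-p).
\]
Since $u+a$ is the midpoint of $u+2a-p$ and $u+p$, it follows that $\Psi_-(u+a)\leq\Psi_-(u+p)$. By (B3) and (B4),
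\[
\Psi_-(u+p)+c=\Psi_+(u+w)=\Psi_-(u+b).
\]
So the restriction of $\Psi_-$ to forms in the original variables satisfies \eqref{eq:ineq}.

For the other direction, start with $(\Omega,\alpha,\beta)$ from Lemma~\ref{lem:discretize}. By an \emph{extension} we mean that each point $x$ is replaced by finitely many points with one further integer coordinate, on which the new $\alpha$ and $\beta$ have maxima $\alpha(x)$ and $\beta(x)$. Extensions preserve \eqref{eq:gaps} and all constraints in the earlier variables. We may therefore treat one quadruple at a time. We may also treat each level set of $V$ separately, so assume $V$ is constant on $\Omega$. By \eqref{eq:gaps}, the integers
\[
\delta=\max(\beta+b)-\max(\beta+a)-c,\qquad \delta'=\max(\alpha-b)-\max(\alpha-a)+c
\]
are nonnegative. We make three extensions, keeping the names $\Omega,\alpha,\beta$ each time.

\emph{The variable $r$.} Put $r=\alpha-\beta$. Then (B1) holds.

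\emph{The variable $p$.} Let $\pi(t)=\min\{\delta+t,\ 0,\ -t,\ \delta'-2t\}$. The four functions
\[
\pi(t)-t,\qquad\pi(t),\qquad\pi(t)+t,\qquad\pi(t)+2t
\]
have maxima $\delta,0,0,\delta'$, attained at $t=-\delta,0,0,\delta'$ respectively. Over every $x\in\Omega$ let $p$ range through one and the same long interval of integers. With $t=a(x)-p$, put
\[
\beta(x,p)=\beta(x)+\pi(t),\qquad\alpha(x,p)=\alpha(x)+\pi(t)+t .
\]
The two middle maxima show that this is an extension. We have $\alpha-\beta=r+a-p$ at every point, so (B2) holds. Writing $\gamma=p+c$, the two outer maxima give
\begin{equation}\label{eq:equalmax}
\max(\beta+\gamma)=\max(\beta+b),\qquad\max(\alpha-\gamma)=\max(\alpha-b).
\end{equation}
Moreover, every level set of $\gamma$ meets every level set of $b$.

\emph{The variable $w$.} For $f\in\{\gamma,b\}$ let $m_f(x)$ be the maximum of $\beta+f$ on the level set of $f$ through $x$, and put $\nu=\min\{m_\gamma,m_b\}$. Define $\nu'$ in the same way from $\alpha-f$. By \eqref{eq:equalmax} and the sentence following it, on every level set $Z$ of $f\in\{\gamma,b\}$ we have
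\[
\max_Z\nu=\max_Z\beta+f(Z),\qquad\max_Z\nu'=\max_Z\alpha-f(Z).
\]
Replace each point by two points with $w=\pm R$. Give the point with $w=R$ the values $(\nu-R,\beta)$ in place of $(\alpha,\beta)$, and the point with $w=-R$ the values $(\alpha,\nu'-R)$. For a large integer $R$ this is an extension. On each level set of $\{f,w\}$ we now have $\max\alpha-\max\beta=f-w$. This is (B3) for $f=\gamma$, and (B4) for $f=b$.
\end{proof}

\subsection{Encoding Post's problem}

\begin{prop}[From Post instances to inequalities]\label{prop:post}
From a Post instance one can compute an inequality system, with exactly one entry having $c=1$, that is not solvable if the instance has an infinite solution and is strongly solvable otherwise.
\end{prop}

\begin{proof}
\emph{An attractor.} For a nonempty word $u$ over $\{0,1\}$ put $g_u(s)=0.u+10^{-|u|}s$, where $0.u$ is read as a decimal fraction. Let $\iota(s,t)=(s,t,s^2,st,t^2)$. For $1\leq r\leq m$ there is a rational affine map $f_r(x)=M_rx+b_r$ of $\R^5$ with
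\[
f_r(\iota(s,t))=\iota\bigl(g_{u_r}(s),g_{v_r}(t)\bigr).
\]
Give $\R^5$ the supremum norm. Expanding the products shows $\|M_r\|\leq\frac1{10}$ and $\|b_r\|\leq\frac19$. So each $f_r$ maps the cube $\Pi=[-1,1]^5$ into itself.

Let $\mc A\subseteq\Pi$ be the set of points $\iota(0.u_{r_1}u_{r_2}\cdots,\ 0.v_{r_1}v_{r_2}\cdots)$, over all infinite sequences. It is compact, and $\mc A=\bigcup_rf_r(\mc A)$. The linear form $x_3-2x_4+x_5$ takes the value $(s-t)^2$ at $\iota(s,t)$. Let $H$ be its kernel. If there is an infinite solution, then $\mc A$ meets $H$. If there is none, the form is positive on $\mc A$, so the convex hull $K$ of $\mc A$ has positive distance from $H$.

\smallskip
\emph{The system.} Let $\mc J=\{0,1,\dots,m,*\}$, and let $(e_j)$ be the standard basis of $\R^{\mc J}$. The unknown $\Psi$ is a function on $(\R^5\times\R^5\times\R)\times\R^{\mc J}$, and we write $\Phi_j=\Psi(\,\cdot\,,e_j)$. Put $\omega=(0,0,1)$. For $1\leq r\leq m$ we impose
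\begin{align}
\Phi_r(x,0,0)&\leq\Phi_0(x,0,0)&&\text{for }x\in\R^5,\label{eq:I1}\\
\Phi_0(0,x,1)&\leq\Phi_r(0,x,1)&&\text{for }x\in\R^5,\label{eq:I2}\\
\Phi_*(x,0,0)+1&\leq\Phi_0(x,0,0)&&\text{for }x\in H,\label{eq:I3}
\end{align}
and, for every vertex $x$ of $\Pi$, the three inequalities
\begin{equation}\label{eq:I4}
\Phi_0(2x,-x,-1),\quad\Phi_r(-x,2f_r(x),2),\quad\Phi_*(-x,0,2)\ \leq\ \Phi_*(\omega).
\end{equation}
Each has the form \eqref{eq:ineq} with rational data, and only \eqref{eq:I3} has $c=1$. Rescaling the argument of $\Psi$ makes the data integral, and affects neither notion of solvability.

\smallskip
\emph{Suppose there is an infinite solution}, and suppose $\Psi$ solves the system. Subtract a constant so that $\Phi_*(\omega)=0$. By convexity, \eqref{eq:I4} holds for all $x\in\Pi$. Let $x\in\Pi$ and $y=f_r(x)$. The point $(y,0,0)$ is the midpoint of $(0,y,1)$ and $(2y,-y,-1)$, and $(0,y,1)$ is the midpoint of $(x,0,0)$ and $(-x,2y,2)$. Hence
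\[
\Phi_0(y,0,0)\leq\tfrac12\Phi_0(0,y,1)\leq\tfrac12\Phi_r(0,y,1)\leq\tfrac14\Phi_r(x,0,0)\leq\tfrac14\Phi_0(x,0,0).
\]
So the maximum $\mu$ of $\Phi_0(\,\cdot\,,0,0)$ on $\mc A$ satisfies $\mu\leq\mu/4$, that is, $\mu\leq0$. Now take $x\in\mc A\cap H$. As $\omega$ is the midpoint of $(x,0,0)$ and $(-x,0,2)$, we get
\[
0=\Phi_*(\omega)\leq\tfrac12\Phi_*(x,0,0)\leq\tfrac12(\mu-1)<0,
\]
a contradiction.

\smallskip
\emph{Suppose there is no infinite solution}, and let $\kappa=\dist(K,H)>0$. The function
\[
\Delta(x,t)=\max_{\|\xi\|_1\leq1}\Bigl(\xi\cdot x-t\max_{k\in K}\xi\cdot k\Bigr)
\]
on $\R^5\times\R$ is convex and Lipschitz, and $\Delta(tx,t)=t\dist(x,K)$ for $t\geq0$. Define convex Lipschitz functions by
\begin{align*}
G_0(x,y,t)&=\Delta(x+2y,\ 1+t),\\
G_r(x,y,t)&=2\Delta\bigl(y+2M_rx+2(1-t)b_r,\ 2-t\bigr),\\
G_*(x,y,t)&=\kappa(1-t/2).
\end{align*}
For these functions, \eqref{eq:I1} reads $4\dist(f_r(x),K)\leq\dist(x,K)$, which holds as $f_r(K)\subseteq K$ and $\|M_r\|\leq\frac1{10}$. Both sides of \eqref{eq:I2} equal $2\dist(x,K)$. Without the constant $1$, inequality \eqref{eq:I3} reads $\kappa\leq\dist(x,K)$ for $x\in H$, which is true. In \eqref{eq:I4} the left sides vanish and the right side is $\kappa/2$.

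It remains to obtain a positive margin everywhere and the right behavior at infinity. For $z=(x,y,t)$ put $\rho_0(z)=\|z-\omega\|_1$, and $\rho_j(z)=\|z\|_1$ for $j\neq0$. In each of the comparisons \eqref{eq:I1}--\eqref{eq:I3}, the function $\rho_j$ on the right exceeds the one on the left by exactly $1$. Set
\[
\Phi_j=\max\{G_j+\eta\rho_j,\ R\rho_j-C\}.
\]
Here we first choose $\eta>0$ so small that the functions $G_j+\eta\rho_j$ satisfy \eqref{eq:I4} strictly. We then choose $R$ greater than their Lipschitz constants for $\|\cdot\|_1$. Lastly we choose $C$ so large that $\Phi_j=G_j+\eta\rho_j$ at the finitely many points occurring in \eqref{eq:I4}. The $\Phi_j$ are convex, they satisfy all the inequalities with some $\eps>0$ in place of $c$, and each $\Phi_j-R\|\cdot\|_1$ is bounded.

Finally let $\mathbf 1=\sum_je_j$ and put
\[
\Psi(z,s)=\max_{j\in\mc J}\bigl(\Phi_j(z)+R'\|s+e_j-\mathbf 1\|_1\bigr)-R'|\mc J| .
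\]
At $s=e_k$, the norm equals $|\mc J|$ for $j=k$ and $|\mc J|-2$ for $j\neq k$. The differences $\Phi_j-\Phi_k$ are bounded, so $\Psi(\,\cdot\,,e_k)=\Phi_k$ for large $R'$. The function $\Psi$ is convex and at bounded distance from $R\|z\|_1+R'\|s\|_1$. Thus the system is strongly solvable.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Given a Post instance, apply Propositions~\ref{prop:post}, \ref{prop:gadget} and \ref{prop:balance} in turn to compute an inequality system, a balance system and a constellation $\mc K$. Exactly one type has $c=1$. So the graph of $W'(\mc K)$ is obtained from that of $W(\mc K)$ by deleting $8\cdot4=32$ vertices.

If the instance has no infinite solution, then the inequality system is strongly solvable. Hence the balance system has a discrete solution and $\mc K$ has a full mirror set. By Proposition~\ref{prop:sufficient} the two groups are quasi-isometric.

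Conversely, if the groups are quasi-isometric, then $\mc K$ has a mirror set by Proposition~\ref{prop:necessary}. Hence the balance system has a convex solution and the inequality system is solvable. So the instance has no infinite solution. Undecidability now follows from Theorem~\ref{thm:post}.

By K\"onig's lemma, an instance has no infinite solution exactly when, for some $n$, no sequence of $n$ indices produces two words one of which is a prefix of the other. These instances can be enumerated. By Theorem~\ref{thm:post} the remaining ones cannot, and so neither can the pairs of groups that are not quasi-isometric.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:constants}]
Fix two groups and an integer $C$. If there is a $C$-quasi-isometry $\phi$ with quasi-inverse $\psi$, then there is one with $\phi(1)=1$. Each value of $\phi$ and $\psi$ then lies in a computable finite set, and each defining inequality involves finitely many values. By compactness, the nonexistence of a $C$-quasi-isometry is detected by a finite search. A computable bound on $C$ would thus enumerate the pairs that are not quasi-isometric, contrary to Theorem~\ref{thm:main}.
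\end{proof}

\section{History of the problem and open questions}\label{sec:history}

\subsection{Known parts of the classification}
Several quasi-isometry invariants of a Coxeter group can be computed from its graph. Examples are the number of ends and, by Moussong's theorem, hyperbolicity; see \cite{Davis}. The same holds for relative hyperbolicity \cite{BHS} and, in the right-angled case, for divergence \cite{Lev}.

Complete answers exist within some families. Dani and Thomas \cite{DT} solve the quasi-isometry problem for a class of hyperbolic right-angled Coxeter groups by means of Bowditch's JSJ tree. Huang \cite{HuangOut} gives an algorithm for pairs of right-angled Artin groups one of which has finite outer automorphism group. By Davis--Januszkiewicz \cite{DJ}, such groups are commensurable with right-angled Coxeter groups. Theorem~\ref{thm:main} shows that results of this kind cannot be extended to all graphs.

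\subsection{Earlier undecidability results}
Arzhantseva, Lafont and Minasyan \cite{ALM} constructed a class of finitely presented groups in which isomorphism is decidable but commensurability is not. Bridson \cite{Bri} showed that one cannot decide whether a group presented by commutators is quasi-isometric to a right-angled Artin group. Those results allow relators that are complicated words. In Theorem~\ref{thm:main} both groups are given by their standard Coxeter presentations.

\subsection{Final remarks}
Our groups contain flats whose dimension grows with the input, and the proof depends on them. It leaves the following cases open.

\begin{qst}[Restricted classes]
Is the quasi-isometry problem decidable for hyperbolic Coxeter groups? Is it decidable for right-angled Coxeter groups with triangle-free defining graphs?
\end{qst}

The proof of Corollary~\ref{cor:constants} places the problem in the class $\Sigma^0_2$ of the arithmetical hierarchy, and Theorem~\ref{thm:main} shows that it is not in $\Pi^0_1$.

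\begin{qst}[Finite certificates]
Can the quasi-isometric pairs of Coxeter groups be recursively enumerated?
\end{qst}

\end{document}
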